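# CONTRACTIBLE OPEN MANIFOLDS WHICH ARE NOT LEAVES OF CODIMENSION ONE FOLIATIONS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Suppose $L$ is a connected open manifold. Sondow [20] asked when $L$ can be a leaf of a foliation of a compact manifold. In codimension one every surface occurs [3]. Ghys [5] and Inaba, Nishimori, Takamura and Tsuchiya [9] found 3-manifolds which do not, and simply connected examples in higher dimensions were later given by Attie and Hurder [1] and by Schweitzer and Souza [18]. In these examples the obstruction is carried by the homotopy or homology groups of $L$, so the arguments say nothing about contractible manifolds. Meniño Cotón and Schweitzer [15] showed that certain exotic $\mathbf R^4$'s are not diffeomorphic to leaves of $C^2$ codimension one foliations, but those manifolds are homeomorphic to a leaf. To our knowledge it has been open whether a contractible manifold can fail to be homeomorphic to a codimension one leaf.

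We prove that for every $n\ge5$ there are continuum many contractible open $n$-manifolds, none of which is homeomorphic to a leaf of a $C^0$ codimension one foliation of a closed manifold (Theorem 7.4). Dimensions three and four are left open.

As in [5], we need compact subsets which cannot recur in a leaf. In a contractible manifold these are hard to come by, since any compact set which embeds in $\mathbf R^n$ can be repeated infinitely often. In dimension three there are none, because a contractible open 3-manifold is an increasing union of handlebodies, by McMillan [14] and the Poincaré conjecture. Contractible open manifolds which embed in no compact manifold are known [11], [6], but the obstructions used there involve the whole end. Our examples contain compact submanifolds which embed in no homology $n$-sphere, and any two copies of one of these must intersect. This is a topological counterpart of Taylor's barriers in exotic $\mathbf R^4$'s [22]. The submanifolds come from a group element which can be killed without changing homology by an infinite process, but not by a finite one. Its existence is deduced from the undecidability of the halting problem.

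Section 2 gives a criterion for a manifold not to be a leaf. Section 3 builds manifolds from towers of groups having five listed properties and states the main theorem. Section 4 supplies the surgery used in the construction. Sections 5 and 6 verify the two parts of the criterion. Section 7 obtains the towers from Steinberg groups.

## 2. The General Method

A **neighborhood of infinity** is an open set with compact complement. A **block** in a manifold $W$ is a compact, simply connected, codimension zero submanifold $K$ such that the images of any two topological embeddings $K\to W$ intersect.

We say that $W$ **drifts** if there are a neighborhood of infinity $E$ and embeddings $h_+,h_-:E\to W$ with the following properties.

(D1) $h_\pm(x)\to\infty$ as $x\to\infty$, and $h_+h_-$ and $h_-h_+$ are the identity near infinity.

(D2) Every neighborhood of infinity $E'\subseteq E$ contains open sets $O_+$ and $O_-$ whose union is a neighborhood of infinity, such that $h_\pm(O_\pm)\subseteq O_\pm$ and $h_\pm^j\to\infty$ uniformly on compact subsets of $O_\pm$.

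The next result is a variant of the argument of Ghys [5].

**Theorem 2.1.** *Let $W$ be a simply connected, one-ended open manifold in which every neighborhood of infinity contains a block. If $W$ is homeomorphic to a leaf of a $C^0$ codimension one foliation of a closed manifold, then $W$ drifts.*

*Proof.* Identify $W$ with a leaf in the closed manifold $M$. Since $W$ is simply connected we may pass to a double cover and assume the foliation is transversely orientable. There is then a transverse one-dimensional foliation ([19]; see [8, Chapter IV]), which is given by a continuous flow $\phi_t$ [23]. We use boxes whose horizontal slices lie in leaves and whose vertical lines are orbit segments. Let $\Lambda$ be the set of limits in $M$ of sequences tending to infinity in $W$. It is compact and saturated, and $\overline W=W\cup\Lambda$.

Suppose $K$ is an embedded copy of a block in some leaf. Loops in $K$ have trivial holonomy, so Reeb's lifting argument gives an embedding of $K\times(-\epsilon,\epsilon)$ in $M$ whose slices lie in leaves and whose vertical lines are orbit segments. If $K$ met $\Lambda$, infinitely many slices would lie in $W$, giving disjoint copies of a block. Hence *no leaf in $\Lambda$ contains a copy of a block*. In particular $W\cap\Lambda=\emptyset$.

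For $x\in W$ let $\tau_\pm(x)\in(0,\infty]$ be the first positive time at which $\phi_{\pm t}(x)\in\overline W$. These functions are bounded away from zero on compact subsets of $W$. They tend to zero at infinity. Indeed, any sequence tending to infinity has a subsequence which converges in a box and whose heights in the box are strictly monotone, and such points have nearby plaques of $W$ on both sides.

Choose a connected neighborhood of infinity $E$ on which $\tau_\pm$ are finite, and put $h_\pm(x)=\phi_{\pm\tau_\pm(x)}(x)$. Chaining boxes along an orbit segment shows that the time of first arrival at a closed saturated set is continuous, and that $h_\pm$ is a local homeomorphism into a leaf of $\overline W$. It is injective, since $x$ is recovered by flowing back. As $E$ contains a block, this leaf is not in $\Lambda$, so it is $W$. The identity $\tau_\mp(h_\pm(x))=\tau_\pm(x)$ now gives (D1).

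Given $E'$, choose $\delta>0$ so that no point of $W-E'$ reaches $\Lambda$ in time less than $\delta$ in either direction. Let $O_\pm$ be the set of $x\in W$ with $\phi_{\pm t}(x)\in\Lambda$ for some $0<t<\delta$. These sets are open and lie in $E'$. Their union contains all points of $W$ near $\Lambda$, so it is a neighborhood of infinity.

For $x\in O_+$ let $\omega(x)$ be the time of first arrival at $\Lambda$. The point $h_+(x)$ is reached earlier, so $h_+(x)\in O_+$. The times $\tau_+(h_+^jx)$ have sum at most $\omega(x)$. Therefore $h_+^jx$ tends to infinity in $W$ and converges along the orbit to a point of $\Lambda$. Thus $\omega(h_+^jx)$ decreases to zero, and by Dini's theorem it does so uniformly on compact sets. This proves (D2) for $O_+$, and $O_-$ is symmetric. □

## 3. The Construction and Main Theorem

Fix $n\ge5$. The letter $p$ denotes an odd prime, and homology is integral unless coefficients are shown. For a group $G$ put $\lambda_1G=G$ and $\lambda_{d+1}G=[G,\lambda_dG](\lambda_dG)^p$, and let $\widehat G$ be the pro-$p$ completion. Let $T(r)$ be the kernel of $GL_r(\mathbf Z_p)\to GL_r(\mathbf F_p)$, and let $T_d\subseteq T(r)$ be the congruence subgroup of level $p^d$. A group has **property FA** if each of its actions on a tree without inversions fixes a vertex.

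An element $\gamma$ of a finitely presented group $\pi$ is **negligible** (at $p$) if there are finitely presented groups $\Pi$ and $H$, homomorphisms $f:\pi\to\Pi$ and $g:H\to\Pi$, a finitely generated subgroup $B$ of $\Pi$, and integers $e\ge0$ and $k\ge1$ with $p^{e+1}\nmid k$, such that:

(a) $f(\gamma)=1$, and $f$ is an isomorphism on $H_1(\,\cdot\,;\mathbf F_p)$.

(b) $H_2(\Pi;\mathbf F_p)$ is spanned by the images of $H_2(\pi;\mathbf F_p)$ and $H_2(H;\mathbf F_p)$.

(c) $g(H)\subseteq[B,B]$, and $k$ annihilates $B/[B,B]$.

(d) $B\subseteq\lambda_{e+1}\Pi$.

When $H$ and $B$ are trivial this is a mod $p$ analogue of being trivial in Levine's algebraic closure [13].

A **$p$-tower** consists of finitely presented groups $G_m$ for $m\ge0$, homomorphisms $\sigma:G_{m+1}\to G_m$, and elements $a_m\in G_m$, such that:

(1) Each $\sigma$ is a homomorphism which is zero on $H_1$ followed by one which is zero on $H_2$.

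(2) $a_m=[g_m,\sigma(a_{m+1})]$ for some $g_m\in G_m$.

(3) Every solvable quotient of $G_m$ is a finite $p$-group, and $G_m$ has property FA.

(4) Each map $\widehat G_m\to\widehat G_0$ has central kernel and open image. There is a continuous homomorphism $\theta:\widehat G_0\to T(5)$ whose image is an open subgroup of $SL_5(\mathbf Z_p)$.

(5) $a_0$ is not negligible.

By (2), each $a_m$ is trivial in every nilpotent quotient of $G_m$.

Let $G$ be a finitely presented group and $A$ a finite subset of $[G,G]$. Let $Q$ be a finite presentation complex of $G$, and form $Y$ by attaching a disk $D_a$ to $Q$ along each $a\in A$. A **model** for $(G,A)$ consists of a closed, simply connected, smooth spin $n$-manifold $N$, a regular neighborhood $U$ of a 2-dimensional polyhedron in $N$, and a homotopy equivalence $Y\to U$, such that:

(M1) $H_j(N)=0$ for $3\le j\le n-3$.

(M2) If $F$ is $\mathbf Z$ or a field, then $H_2(Y;F)\to H_2(N;F)$ is onto with kernel $H_2(Q;F)$.

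Thus $H_2(N)=\mathbf Z^A$, and the homology of $N$ is free and lies in degrees $0$, $2$, $n-2$ and $n$. The **core** of the model is $N-\operatorname{int}U$. By general position the core is simply connected, and its boundary has fundamental group $G/\langle\langle A\rangle\rangle$.

Given models for $(G,A)$ and $(G',A')$, take their connected sum along small balls centered on the boundaries of the cores. The result is a model for $(G*G',A\cup A')$, and its core is the boundary connected sum of the two cores.

The next two lemmas are proved in Section 4.

**Lemma 3.1.** *For $\gamma\in[G,G]$, the pair $(G,\{\gamma\})$ has a model whose core $K$ contains in its interior a compact, simply connected, codimension zero submanifold $K^\flat$ with the following properties: $\partial K^\flat$ is connected, $\pi_1(\partial K^\flat)=G$, and $\gamma$ is null-homotopic in $K-\operatorname{int}K^\flat$.*

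**Lemma 3.2.** *Let $(N,U)$ be a model for $(G,A)$ with core $K$. Let $G'$ be finitely presented, let $A'\subseteq[G',G']$ be finite, and let $\sigma:G'\to G$ factor as in (1). Assume that $A\subseteq[G,\langle\langle\sigma A'\rangle\rangle]$. Then surgeries in $\operatorname{int}U$, first on circles representing $\sigma A'$ and then on 2-spheres, produce a model $(N',U')$ for $(G',A')$ with core $K'$ such that:*

(i) *$K\subseteq\operatorname{int}K'$, and the inclusion is zero on reduced homology with coefficients in any field.*

(ii) *The map $\pi_1(U')\to\pi_1(N'-\operatorname{int}K)=G/\langle\langle\sigma A'\rangle\rangle$ is induced by $\sigma$.*

**Construction 3.3.** *Let $p_0<p_1<\cdots$ be odd primes, and for each $i$ choose a $p_i$-tower $(G^i_m,a^i_m)$. Put*
$$J_s=G^0_s*G^1_{s-1}*\cdots*G^s_0,\qquad A_s=\{a^0_s,a^1_{s-1},\dots,a^s_0\}.$$
*Let $K^i$ be the core which Lemma 3.1 provides for $(G^i_0,\{a^i_0\})$. Define models $(N_s,U_s)$ for $(J_s,A_s)$, with cores $L_s$, as follows. Begin with the model whose core is $L_0=K^0$. Given $(N_s,U_s)$, apply Lemma 3.2 to the free product of the maps $\sigma$. Then, away from $L_s$, take the connected sum with the model whose core is $K^{s+1}$. Let $W=\bigcup L_s$ and $E_s=W-L_s$.*

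The manifold $W$ is smooth, open and one-ended. Each $L_s$ is simply connected, and $W$ is acyclic over every field by Lemma 3.2(i). Hence $W$ is contractible. Note that $E_s$ contains a copy of $K^{s+1}$.

We record the fundamental groups at infinity. For $s\ge m$, the group $\pi_1(N_s-\operatorname{int}L_m)$ is the quotient of $J_m$ by the images of $A_m,\dots,A_s$. Here $J_{j+1}\to J_j$ is given by the maps $\sigma$ on the old factors and is trivial on the new one. Removing $U_s$ does not change this group, so $\pi_1(E_m)$ is the quotient of $J_m$ by the images of all $A_j$ with $j\ge m$. Inclusions induce the evident maps, up to conjugacy. By (2) and (3),

$$\text{the pro-}p_i\text{ completion of }\pi_1(E_m)\text{ is }\widehat G^{\,i}_{m-i}\ \text{ for } m\ge i. \tag{$*$}$$

**Theorem 3.4.** *Let $W$ be as in Construction 3.3. Then each $K^i$ is a block in $W$, and $W$ does not drift.*

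The first assertion is proved in Section 5 and the second in Section 6. Theorem 2.1 then gives the following.

**Corollary 3.5.** *$W$ is not homeomorphic to a leaf of a $C^0$ codimension one foliation of a closed manifold.* □

## 4. Surgery on Models

Since $n\ge5$, maps of 2-complexes into $n$-manifolds can be approximated by embeddings and moved off other 2-complexes. Surgeries on circles are framed so as to preserve the spin structure. If $V'$ results from $V$ by surgery on circles, the trace is homotopy equivalent to $V$ with disks attached along those circles, and it is obtained from $V'$ by attaching $(n-1)$-cells. So the inclusion of $V'$ in the trace is 3-connected.

*Proof of Lemma 3.1.* Embed a polyhedron homotopy equivalent to $Q$ in $S^n$, with regular neighborhood $V$, and let $K^\flat=S^n-\operatorname{int}V$. This is simply connected, and $\pi_1(\partial V)=G$. Surgery on a circle in $\operatorname{int}V$ representing $\gamma$ gives $V'\subseteq N$. Lift $Y$ from the trace to $V'$, approximate by an embedding, and let $U\subseteq\operatorname{int}V'$ be a regular neighborhood. The manifold $N$ is $S^2\times S^{n-2}$, and (M2) holds because $H_2(N;F)=H_2(S^n\cup D_\gamma;F)$. Finally, $K-\operatorname{int}K^\flat=V'-\operatorname{int}U$ has fundamental group $G/\langle\langle\gamma\rangle\rangle$. □

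*Proof of Lemma 3.2.* Let $Q'\subseteq Y'$ be the complexes for $(G',A')$. Call a map $j$ from $Q'$ to a connected space **null** if it is chain homotopic to zero on reduced chains. Explicitly, the image of each edge $\varepsilon$ should bound a 2-chain $c(\varepsilon)$, in such a way that the cycle $j(\delta)-c(\partial\delta)$ is null-homologous for each 2-cell $\delta$. A null map is zero on reduced homology with any coefficients.

The homomorphism $\sigma$ is induced by a null map $Q'\to Q$. To see this, factor a map inducing $\sigma$ through a presentation complex of the intermediate group in (1), and choose the chains $c(\varepsilon)$ there. The resulting cycles in $Q$ vanish in $H_2(G)$, so they are spherical. Alter the map on each 2-cell by the corresponding sphere.

*The circles.* Perform surgery on circles representing the elements $\sigma(a')$, obtaining $U_1\subseteq N_1$. The trace for $U$ is homotopy equivalent to $Y_1=Y\cup\bigcup_{a'}D_{a'}$. The manifold $N_1$ is a connected sum of $N$ with copies of $S^2\times S^{n-2}$. The map $H_2(Y_1;F)=H_2(U_1;F)\to H_2(N_1;F)$ is onto with kernel $H_2(Q;F)$. So $H_2(N_1)=\mathbf Z^A\oplus\mathbf Z^{A'}$, with coordinates given by the coefficients of the disks.

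*The spheres.* By hypothesis, each $a\in A$ bounds a singular disk in $Q\cup\bigcup D_{a'}$ which passes over each $D_{a'}$ algebraically zero times. Together with $D_a$ it forms a sphere whose class is the basis vector $a$. Represent these classes by disjoint embedded spheres $S_a\subseteq\operatorname{int}U_1$. Their normal bundles are trivial because $N_1$ is spin. Let $U_1^\circ\subseteq N_1^\circ$ be obtained by deleting tubular neighborhoods of the $S_a$, and let $U_2\subseteq N'$ be the results of surgery on them.

The $S_a$ form part of a basis, so they have dual $(n-2)$-cycles in $N_1$. Hence $H_j(N_1^\circ)=H_j(N_1)$ for $j\le n-3$. It follows that $N'$ is simply connected and spin, satisfies (M1), and has $H_2(N')=\mathbf Z^{A'}$.

*The new neighborhood.* The null map $Q'\to Q$ extends to $Y'\to Y_1$, carrying $D_{a'}$ to $D_{a'}$. Lift this map to $U_1$ and move it into $U_1^\circ$. Its restriction to $Q'$ is null in $U_1$, and we can make it null in $U_1^\circ$. Indeed, $U_1^\circ\to U_1$ is an isomorphism on $H_1$ and is onto on $H_2$. The kernel on $H_2$ is zero if $n\ge6$, and is generated by the meridian spheres of the $S_a$ if $n=5$. So it suffices to alter the map on the 2-cells of $Q'$ by meridian spheres.

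Approximate the map by an embedding, and let $U'\subseteq\operatorname{int}U_2$ be a regular neighborhood. Then (M2) and (ii) hold by construction, and $K=N'-\operatorname{int}U_2$ lies in the interior of $K'=N'-\operatorname{int}U'$.

*Proof of (i).* The map $H_j(U_2)\to H_j(N')$ is onto for $j<n$. For $j=2$ this follows from (M2). For $j=n-2$, consider the belt spheres of the circle surgeries. The intersection number of such a sphere with a 2-cycle is, up to sign, the coefficient of the corresponding disk $D_{a'}$. So the belt spheres have intersection number zero with each $S_a$, and are homologous in $U_1$ to cycles in $U_1^\circ$. These cycles pair unimodularly with $H_2(N')$, so they generate $H_{n-2}(N')$.

Now use coefficients in a field. For $j<n$ the boundary map $H_j(N',U_2)\to H_{j-1}(U_2)$ is injective, by the preceding paragraph. The boundary of a class in $H_j(N',U')$ lies in the kernel of $H_{j-1}(U')\to H_{j-1}(N')$. By (M2) this kernel comes from the reduced homology of $Q'$, which dies in $U_2$. Hence $H_j(N',U')\to H_j(N',U_2)$ is zero for $j<n$. By Poincaré–Lefschetz duality this is (i). □

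## 5. Blocks in $W$

Fix $i$, and write $p=p_i$, $\pi=G^i_0$, $\gamma=a^i_0$ and $K=K^i$. Let $K^\flat$ be as in Lemma 3.1. For an embedding $u:K\to W$ put $C_u=W-u(\operatorname{int}K^\flat)$. The boundary of $C_u$ is bicollared in $W$ and has fundamental group $\pi$.

We use Stallings' theorem [21]: a homomorphism $G\to G'$ which is an isomorphism on $H_1(\,\cdot\,;\mathbf F_p)$ and onto on $H_2(\,\cdot\,;\mathbf F_p)$ induces isomorphisms $G/\lambda_dG\to G'/\lambda_dG'$ for all $d$. Consequently any homomorphism from $G$ to a pro-$p$ group extends uniquely to $G'$, with the same closure of the image.

**Lemma 5.1.** *Let $m\ge i$, and let $u:K\to\operatorname{int}L_m$ be an embedding. Then some homomorphism from $\pi_1(C_u)$ to a finite $p$-group is non-trivial on the image of $G^i_{m-i}$.*

*Proof.* Suppose not. We show that $\gamma$ is negligible, contrary to (5).

By Mayer–Vietoris, $H_1(C_u)=H_1(\pi)$, so each $\pi_1(C_u)/\lambda_d\pi_1(C_u)$ is a finite $p$-group. The other free factors of $J_m$ have no non-trivial finite $p$-quotients. Hence the image of $J_m$ lies in $\lambda_d\pi_1(C_u)$ for every $d$. Let $k$ be the order of $H_1(J_m)$, and let $p^e$ be the largest power of $p$ dividing $k$. Since $J_m$ is finitely generated, there is an $s>m$ such that its image lies in $\lambda_{e+1}\pi_1(C_u\cap L_s)$.

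Put $X=N_s-u(\operatorname{int}K^\flat)$, $\Pi=\pi_1(X)$ and $H=\pi_1(U_s)$. Let $f$ and $g$ be induced by the inclusions of $\partial X$ and $U_s$, and let $B$ be the image of $J_m$ in $\Pi$. Then (d) holds by the choice of $s$. Condition (c) holds because $\pi_1(U_s)$ maps into the commutator subgroup of $\pi_1(N_s-\operatorname{int}L_m)$, which is a quotient of $J_m$. Lemma 3.1 gives $f(\gamma)=1$.

Consider the Mayer–Vietoris sequence with coefficients in $\mathbf F_p$:
$$H_2(\partial X)\to H_2(K^\flat)\oplus H_2(X)\to H_2(N_s)\to H_1(\partial X)\to H_1(X)\to0.$$
The subspace $U_s$ of $X$ carries all of $H_2(N_s)$. Thus $H_1(\partial X)\to H_1(X)$ is an isomorphism, and $H_2(X)$ is spanned by classes from $\partial X$ and $U_s$. Since $H_2(X)$ maps onto $H_2(\Pi)$, this gives (a) and (b). □

**Lemma 5.2.** *$K$ is a block in $W$.*

*Proof.* Suppose $u_1$ and $u_2$ are embeddings of $K$ with disjoint images. Choose $m\ge i$ so that both images lie in $\operatorname{int}L_m$, and put $G=G^i_{m-i}$ and $C=C_{u_1}\cap C_{u_2}$. Lemma 5.1 gives homomorphisms $\varphi_j$ from $\pi_1(C_{u_j})$ to finite $p$-groups $P_j$, both non-trivial on $G$. They define
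$$\varphi:\pi_1(C)\to P=P_1\times P_2.$$
The two boundary components of $C$ give a map $\pi*\pi\to\pi_1(C)$. Since $W$ is acyclic and $K^\flat$ is simply connected, this map satisfies the hypotheses of Stallings' theorem. Moreover $\varphi$ takes the $j$th free factor into $P_j$.

Let $V=\mathbf Z_p[P]$. The group $V\rtimes P$ is a solvable pro-$p$ group. Map $\pi*\pi$ to it by sending $x$ in the first factor to $(0,\varphi(x))$, and $x$ in the second factor to $(\varphi(x)-1,\varphi(x))$. Extend this to a homomorphism $x\mapsto(c(x),\varphi(x))$ on $\pi_1(C)$. Let $\epsilon_j:V\to\mathbf Z_p[P/P_j]$ be the projections. The identities
$$\epsilon_2\,c(x)=0,\qquad \epsilon_1\,c(x)=\epsilon_1(\varphi(x)-1)$$
define a closed subgroup of $V\rtimes P$ which contains the images of both free factors. So they hold for all $x\in\pi_1(C)$.

By (3) the image of $G$ in $V\rtimes P$ is finite. It therefore projects isomorphically onto $\varphi(G)$. Since $V$ is a free $\mathbf Z_p[\varphi(G)]$-module, $H^1(\varphi(G);V)=0$. So there is a $v\in V$ with $c(x)=\varphi(x)v-v$ for all $x\in G$. Then $\epsilon_2(v)$ and $\epsilon_1(v-1)$ are invariant under $\varphi(G)$.

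But $\varphi(G)$ lies in neither $P_1$ nor $P_2$. Hence all its orbits on $P/P_1$ and on $P/P_2$ have size divisible by $p$. It follows that the augmentations of $v$ and $v-1$ are both divisible by $p$, which is impossible. □

## 6. The End of $W$

The groups $T_d$ satisfy $[T_c,T_d]\subseteq T_{c+d}$. Since $p$ is odd, if $x\in T_d-T_{d+1}$ and $p^v$ exactly divides $k$, then $x^k\in T_{d+v}-T_{d+v+1}$. In particular $T(r)$ is torsion free.

**Lemma 6.1.** *Let $B$ be a group whose abelianization is annihilated by $k$, where $p^{e+1}\nmid k$.*

(i) *Any homomorphism $B\to T(r)/T_d$ whose image lies in that of $T_{e+1}$ is trivial on $[B,B]$.*

(ii) *Any homomorphism $B\to T_{e+1}$ is trivial.*

*Proof.* For (i), let $j\le d$ be maximal such that the image lies in $T_j/T_d$. If $2j\ge d$ we are done. Otherwise $j\ge e+1$, and some $b\in B$ maps outside $T_{j+1}$. Then $b^k$ maps outside $T_{j+e+1}$, which contains $T_{2j}$. This contradicts $b^k\in[B,B]$.

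In (ii), the image is abelian by (i). It is therefore torsion, and so trivial. □

The following argument passes information from one iterate of a map to the next, in the manner of Wright's ratchet lemma [24].

**Lemma 6.2.** *$W$ does not drift.*

*Proof.* Suppose it does. Write $p=p_0$ and $G_m=G^0_m$. By $(*)$ the pro-$p$ completion of $\pi_1(E_m)$ is $\widehat G_m$. Choose $m$ so that $h_\pm$ are defined on $E_m$ and carry it into $E_0$. Choose $O_\pm\subseteq E_m$ as in (D2), and $\ell\ge m$ with $E_\ell\subseteq O_+\cup O_-$.

The cover of $E_\ell$ by its intersections with $O_+$ and $O_-$ gives an action of $\pi_1(E_\ell)$ on a tree. The vertices are the components of the preimages of these two sets in the universal cover, and the edges are the components of the preimage of their intersection. By property FA, the image of $G_\ell$ fixes a vertex. So, after conjugation, it lies in the image of the fundamental group of one component, say a component of $O_+\cap E_\ell$. The other case is symmetric. Write $h=h_+$.

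There is thus a map $\beta$ from a finite bouquet of circles into $O_+\cap E_\ell$ whose fundamental group $F=\langle x_1,\dots,x_r\rangle$ has the same image in $\pi_1(E_\ell)$ as a conjugate of $G_\ell$. Let $p^e$ be the order of $H_1(G_\ell)$. Then
$$x_i^{p^e}\in[F,F]\,w_i$$
for some elements $w_i\in F$ which are trivial in $\pi_1(E_\ell)$.

Let $\iota,\eta:\widehat G_m\to\widehat G_0$ be induced by inclusion and by $h$, respectively. By (D1), the inclusion $E_s\to E_0$ factors through $h|_{E_m}$ for large $s$. So $\eta$ has open image, by (4). Let $\alpha_j:F\to\widehat G_m$ be induced by $h^j\beta$. Then $\iota\alpha_{j+1}$ is conjugate to $\eta\alpha_j$.

*Claim. For every $j$, the closure of $\iota\alpha_j(F)$ is open, and each $\iota\alpha_j(w_i)$ has open centralizer.*

This holds for $j=0$ by (4). Assume it for $j$. By (3), the closure of the commutator subgroup of any open subgroup of $\widehat G_m$ is open. Let $Z$ be the kernel of $\iota$, which is central, and let $D$ be the closure of $\alpha_j(F)$. Then $DZ$ is open, and $[DZ,DZ]=[D,D]$. Hence $D$ is open.

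Next put $w=\alpha_j(w_i)$, and let $O$ be the preimage under $\iota$ of the centralizer of $\iota(w)$. The map $y\mapsto[w,y]$ is a homomorphism $O\to Z$. So $w$ centralizes the closure of $[O,O]$, which is open. Since $\eta$ takes open subgroups to open subgroups, the claim follows for $j+1$.

An element of $T(5)\cap SL_5(\mathbf Z_p)$ which centralizes an open subgroup of $SL_5(\mathbf Z_p)$ is a scalar of finite order, hence trivial. By the claim, $\theta\iota\alpha_j(F)$ is therefore a non-trivial group whose abelianization is annihilated by $p^e$.

By (1), the image of $G_s$ lies in the $s$th derived subgroup of $G_0$. So $\theta$ takes the image of $\pi_1(E_s)$ into $T_{2^s}$. By (D2), $h^j\beta$ lies in $E_{e+1}$ for large $j$. Then $\theta\iota\alpha_j(F)\subseteq T_{e+1}$, contradicting Lemma 6.1(ii). □

This completes the proof of Theorem 3.4.

## 7. The Examples

It remains to construct $p$-towers. We first give a way to recognize non-negligible elements.

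**Lemma 7.1.** *If $\gamma\in\pi$ is negligible, then $\varphi(\gamma)=1$ for every homomorphism $\varphi:\pi\to T(r)$.*

*Proof.* We construct homomorphisms $\psi_d:\Pi\to T(r)/T_d$ such that $\psi_df$ is the reduction of $\varphi$. This suffices, because $f(\gamma)=1$. The case $d=1$ is trivial.

Given $\psi_d$, conditions (c) and (d) and Lemma 6.1(i) show that $\psi_dg$ is trivial. The obstruction to lifting $\psi_d$ lies in $H^2(\Pi;T_d/T_{d+1})$, where the coefficients are an $\mathbf F_p$-vector space with trivial action. It pulls back to zero on $\pi$ and on $H$, so it vanishes by (b). The composite of a lift with $f$ differs from the reduction of $\varphi$ by a homomorphism $\pi\to T_d/T_{d+1}$. By (a) this homomorphism extends to $\Pi$, and we use the extension to correct the lift. □

Next we encode a Turing machine in a monoid, in the manner used for undecidability results on finite semigroups such as [7]. Fix a deterministic machine whose set of non-halting inputs is not recursively enumerable. Write configurations as words in the tape symbols, the states, and an end marker $\#$. Let $b_0$ be the blank. An instruction which in state $q$ reads $a$, writes $b$, and enters state $q'$ gives the rules
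$$qac\to bq'c,\qquad qa\#\to bq'b_0\#$$
if it moves right, and
$$cqa\to q'cb,\qquad \#qa\to\#q'b_0b$$
if it moves left. Here $c$ ranges over the tape symbols. At most one rule applies to a word containing exactly one state letter.

Let $S$ be the monoid generated by these letters and a central letter $t$, with a relation $l=tl'$ for each rule $l\to l'$. Let $R=\mathbf Z[S]$, a finitely presented ring. Let $I$ be the ideal generated by $p$ and the generators of $S$. Each $R/I^k$ is a finite local ring with residue field $\mathbf F_p$.

**Lemma 7.2.** *Let $y_0,y_1,\dots$ be the successive configurations of the machine on some input.*

(i) *If the machine does not halt, then $y_j=t^ky_{j+k}$ in $R$ for all $j$ and $k$.*

(ii) *If it halts, there is a ring homomorphism $R\to M_r(\mathbf Z)$ which takes $I$ into $pM_r(\mathbf Z)$ and does not kill $y_0$.*

*Proof.* Part (i) is immediate. For (ii), any word equal to $y_0$ in $S$ consists of $i$ letters $t$ interspersed in a word $y$ with exactly one state letter. Let $\nu(y)$ be the number of rewriting steps from $y$ to a terminal word $y^*$. The relations preserve $i+\nu(y)$ and $y^*$, and each rule changes length by at most one. So the words representing $y_0$ have bounded length.

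Thus the set $\Omega$ of right factors of $y_0$ in $S$ is finite, and each $s\in\Omega$ has a longest representing word, of length $\ell(s)$ say. The elements of $S-\Omega$ span a left ideal of $\mathbf Q[S]$. The quotient module has basis $\{p^{-\ell(s)}s:s\in\Omega\}$. If $x$ is a generator and $xs\in\Omega$, then $\ell(xs)>\ell(s)$. So in this basis every generator acts by an integer matrix divisible by $p$. Finally $y_0\cdot1=y_0\ne0$. □

The Steinberg group $St_5(R)$ has generators $x_{ij}(a)$, additive in $a\in R$, which satisfy $[x_{ij}(a),x_{jk}(b)]=x_{ik}(ab)$ for distinct $i,j,k$, together with the usual commuting relations [17]. We use the following facts.

- $St_5(R)$ is finitely presented, since $R$ is a finitely presented ring [12].
- $St_5(R)$ has Kazhdan's property (T), since $R$ is finitely generated [4].
- Property (T) passes to subgroups of finite index and to central extensions with finite abelianization, and it implies FA [2].
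- If $R_0$ is a local ring, the kernel of $St_5(R_0)\to GL_5(R_0)$ is central. This follows from injective stability [10] and the centrality of stable $K_2$ [17].

We also use Schur's theorem: if the center of a group has finite index $k$, then the commutator subgroup is finite and has exponent dividing $k$. As Steinberg groups are perfect, it follows that $St_5(R/I^k)$ is finite.

**Proposition 7.3.** *There is a $p$-tower for every odd prime $p$.*

*Proof.* For an ideal $\mathfrak a$, let $\Gamma(\mathfrak a)$ be the kernel of $St_5(R)\to St_5(R/\mathfrak a)$. It is the normal closure of the elements $x_{ij}(a)$ with $a\in\mathfrak a$. Put $\Gamma=\Gamma(I)$, and let $\Delta_0=\Gamma$ and $\Delta_{j+1}=[\Delta_j,\Delta_j]$.

The commutator relation gives $\Gamma(\mathfrak a^2)\subseteq[\Gamma(\mathfrak a),\Gamma(\mathfrak a)]$, so $\Gamma(I^{2^j})\subseteq\Delta_j$. The finite group $\Gamma/\Gamma(I^k)$ is a central extension of a subgroup of the $p$-group $1+M_5(I/I^k)$, so it is nilpotent. It is generated by elements of $p$-power order, so it is a $p$-group. Hence each $\Delta_j$ has $p$-power index in $\Gamma$, is finitely presented, and has property (T).

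*The groups.* For a group $\Delta=F/\mathcal R$ with $F$ free, put $E_\Delta=F/[F,\mathcal R]$ and $\widetilde\Delta=[E_\Delta,E_\Delta]$. We recall the standard properties of this construction [16]. The map $H_2(E_\Delta)\to H_2(\Delta)$ is zero. The group $\widetilde\Delta$ is a central extension of $[\Delta,\Delta]$ by $H_2(\Delta)$, and it is functorial in $\Delta$. It is generated by the elements $x\wedge y$, defined as commutators of lifts of $x,y\in\Delta$. For any central extension $E\to\Delta$ there is a homomorphism $\widetilde\Delta\to E$ taking $x\wedge y$ to the commutator of lifts of $x$ and $y$.

Put $G_0=\Gamma$ and $G_m=\widetilde\Delta_{3m}$ for $m\ge1$, with the natural maps $\sigma$. These groups are finitely presented.

*Property (1).* The map $\widetilde\Delta_{j+1}\to\widetilde\Delta_j$ is zero on $H_1$, because elements of $\Delta_{j+1}$ lift to $\widetilde\Delta_j$. The map $\widetilde\Delta_0\to\Gamma$ is zero on $H_2$, because it factors through $E_\Gamma$. It remains to show that $\widetilde\Delta_{j+2}\to\widetilde\Delta_j$ is zero on $H_2$.

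Let $E=E_{\widetilde\Delta_j}$, and let $Z$ be the kernel of the surjection $E\to\widetilde\Delta_j\to\Delta_{j+1}$. Then $[[Z,E],E]=1$, so $Z$ centralizes $[E,E]$ by the three subgroups lemma. Thus $[E,E]$ is a central extension of $\Delta_{j+2}$. The resulting map $\widetilde\Delta_{j+2}\to E$ lifts $\widetilde\Delta_{j+2}\to\widetilde\Delta_j$, as one checks on the generators $x\wedge y$. Since $H_2(E)\to H_2(\widetilde\Delta_j)$ is zero, (1) follows.

*Property (3).* This has been shown for $\Gamma$. The quotient of $\widetilde\Delta_j$ by its $\ell$th derived subgroup is the commutator subgroup of a central extension of the finite $p$-group $\Delta_j/\Delta_{j+\ell+1}$. By Schur's theorem it is a finite $p$-group. In particular $\widetilde\Delta_j$ has finite abelianization, so it has properties (T) and FA.

*Property (4).* For $m\ge1$, the group $G_m$ is a central extension of $\Delta_{3m+1}$, which is normal of $p$-power index in $\Gamma$. This gives the first assertion. The homomorphism $R\to\mathbf Z$ killing the generators of $S$ induces $\theta$. The image of $\theta$ contains the elementary matrices $e_{ij}(p)$, so it is open in $SL_5(\mathbf Z_p)$.

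*Property (5).* Each input, with initial configuration $y_0$, determines the element $x_{13}(y_0)\in\Gamma$. A word for this element in fixed generators of $\Gamma$ can be computed from the input.

The words representing negligible elements of $\Gamma$ form a recursively enumerable set. Indeed, one can list all candidates for the data in (a)–(d), and each condition, when true, can be verified by a finite search. For (b), note that $H_2(\Pi;\mathbf F_p)$ is the quotient of the second homology of a finite presentation complex by the span of the spherical classes, and these can be enumerated.

If the machine halts, Lemma 7.2(ii) gives a homomorphism $\Gamma\to T(5r)$ which does not kill $x_{13}(y_0)$. That element is then non-negligible, by Lemma 7.1. So the inputs giving negligible elements form a recursively enumerable subset of the non-halting inputs. This subset must be proper. Fix a non-halting input for which $a_0=x_{13}(y_0)$ is not negligible.

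*Property (2).* Put $j_0=0$ and $j_m=j_{m-1}+8^m$. Define
$$z_m=x_{13}(y_{j_m}),\quad f_m=x_{21}(t^{8^m})\qquad(m\text{ even}),$$
$$z_m=x_{23}(y_{j_m}),\quad f_m=x_{12}(t^{8^m})\qquad(m\text{ odd}).$$
By Lemma 7.2(i), we have $z_m=[f_{m+1},z_{m+1}]$, and each $z_m$ lies in every $\Delta_j$. Also $f_m\in\Delta_{3m}$.

For $m\ge1$ put $a_m=f_{m+1}\wedge z_{m+1}\in G_m$. This is a lift of $z_m$, and $a_0=z_0$. The element $f_{m+1}$ lies in $\Delta_{3m+1}$, so it has a lift $g_m\in G_m$. Since $\sigma(a_{m+1})$ is a lift of $z_{m+1}$, we get $a_m=[g_m,\sigma(a_{m+1})]$. □

**Theorem 7.4.** *For every $n\ge5$ there are continuum many pairwise non-homeomorphic, smooth, contractible open $n$-manifolds $W$ with the following properties.*

(i) *$W$ is not homeomorphic to a leaf of any $C^0$ codimension one foliation of a closed manifold.*

(ii) *$W$ contains a compact, simply connected, codimension zero submanifold $K$ such that any two copies of $K$ in $W$ intersect, and $K$ embeds in no homology $n$-sphere. In particular $K$ does not embed in $\mathbf R^n$.*

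*Proof.* Given an infinite set $\mathcal P$ of odd primes, apply Construction 3.3 to the towers of Proposition 7.3. Corollary 3.5 gives (i).

For (ii) take $K=K^0$, which is a block by Theorem 3.4. Suppose $K$ embeds in a homology $n$-sphere, and let $\Pi$ be the fundamental group of the complement of $\operatorname{int}K^\flat$. By Mayer–Vietoris, $G^0_0\to\Pi$ satisfies (a)–(d) for the element $a^0_0$, with $H$ and $B$ trivial. This contradicts (5).

Finally, by $(*)$, (3) and (4), an odd prime $p$ belongs to $\mathcal P$ if and only if the inverse sequence of pro-$p$ completions of the groups $\pi_1(E_m)$ is not pro-trivial. So distinct sets $\mathcal P$ give non-homeomorphic manifolds. □
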